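\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\msup}{SS}

\title[Lagrangian mean curvature flows through singularities]
{Generalized Lagrangian mean curvature flows in cotangent bundles: existence through singularities and convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

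\begin{document}

\begin{abstract}
Smoczyk, Tsui and Wang proposed the generalized Lagrangian mean curvature flow as a way to deform an exact Lagrangian in a cotangent bundle to the zero section. We show that the flow does this once it is continued through its singularities. For every closed exact Lagrangian in the cotangent bundle of any closed Riemannian manifold, we construct a unique weak solution for all time. It agrees with the classical flow while the latter is smooth and embedded. After a finite time it is a smooth graph, and it converges smoothly and exponentially to the zero section. No smallness, symmetry or calibration condition is assumed. Weak solutions are microlocal sheaves, and they are obtained by truncation in a $t$-structure generated by smooth subsolutions.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,\sigma)$ be a closed connected Riemannian manifold of dimension $n$. The metric gives $T^*\Sigma$ an almost K\"ahler structure and a horizontal Lagrangian distribution, from which one measures the Lagrangian angle $\theta$ of a Lagrangian submanifold. The generalized Lagrangian mean curvature flow of \cite{SW2,STW} is the motion with velocity $J\nabla\theta$. It preserves exactness, and it is the ordinary mean curvature flow when $\sigma$ is flat. For the graph of $du$ it reads
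\begin{equation}\label{graph}
\partial_tu=\vartheta(\nabla^2u):=\sum_{i=1}^n\arctan\lambda_i(\nabla^2u).
\end{equation}

With Arnol'd's nearby Lagrangian conjecture in mind, Smoczyk, Tsui and Wang \cite{STW} proposed this flow as a canonical deformation of an exact Lagrangian to the zero section. They proved convergence for graphs with small Hessian over a positively curved base, and Jin and Liu \cite{JL} removed the curvature assumption. Over a flat base there are results under convexity conditions and their generalizations, see \cite{SW1,LW}. For general initial data one cannot expect a smooth solution. Neves \cite{N} found finite time singularities in every Hamiltonian isotopy class in a Calabi--Yau surface, and a counterexample to the nearby Lagrangian conjecture has been announced in \cite{O}. The question is therefore whether the flow has a canonical continuation through its singularities, and whether that continuation reaches the zero section. In this article we answer both parts affirmatively.

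The objects that we evolve are sheaves on $\Sigma\times\R$ in Tamarkin's category $\T(\Sigma)$, which is reviewed in \S2. The graph of $du$ corresponds to the constant sheaf $E_u$ on the epigraph of $u$. By a theorem of Guillermou \cite{G}, every closed connected embedded exact Lagrangian, together with a primitive of the Liouville form, determines an object of $\T(\Sigma)$. The Lagrangian is recovered from the microsupport of this object, and in the same way every $F\in\T(\Sigma)$ has an underlying closed set $M(F)\subset T^*\Sigma$. The category carries an interleaving distance, written $\dist$, which extends the $C^0$ distance of potentials and is the counterpart of Viterbo's spectral distance \cite{GV}. Weak solutions are defined in Definition \ref{weak} by comparison with smooth test functions.

\begin{thm}\label{thm1}
Every $F_0\in\T(\Sigma)$ that is cohomologically bounded above is the initial value of a weak solution $(F_t)_{t\ge0}$ of the generalized Lagrangian mean curvature flow. The solution is unique up to a unique isomorphism and depends functorially on $F_0$. Restarting it at any time gives the same solution. For any two weak solutions, $\dist(F_t,F'_t)$ is nonincreasing.
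\end{thm}

The weak solution extends the classical one.

\begin{thm}\label{thm2}
Let $M_0\subset T^*\Sigma$ be a closed connected embedded exact Lagrangian, and let $F$ be the weak solution that starts from its sheaf.
\begin{enumerate}[\rm(a)]
\item As long as the classical flow $M_t$ is smooth and its Legendrian lift is embedded, $F_t$ is a simple sheaf along that lift and $M(F_t)=M_t$. This holds in particular while $M_t$ is smooth and embedded.
\item $\dist(F_s,F_t)\le|s-t|\max_{M_0}|\theta|$ for all $s,t\ge0$.
\item On each bounded time interval, the sets $M(F_t)$ lie in a fixed compact subset of $T^*\Sigma$.
\end{enumerate}
\end{thm}

Our main result says that all singularities disappear in finite time.

\begin{thm}\label{thm3}
There is a constant $C=C(\Sigma,\sigma)$ with the following property. Let $M_0\subset T^*\Sigma$ be any closed connected embedded exact Lagrangian and let $F$ be its weak solution. Then for
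\[t\ge T:=C\,(1+\dist(F_0,E_0))\]
we have $F_t\cong E_{u(\cdot,t)}$, where $u$ is a smooth solution of \eqref{graph}. As $t\to\infty$, the graphs $M(F_t)$ of $du$ converge to the zero section exponentially fast in every $C^k$ norm.
\end{thm}

This has a consequence for the classical flow alone. If $M_t$ stays smooth and embedded on $[0,T]$, then it does so forever and converges to the zero section.

The existence of a flow through singularities that respects the Floer theory of a Lagrangian was conjectured in the Calabi--Yau setting by Joyce \cite{J}, following Thomas and Yau \cite{TY}. A conjectural categorical picture is developed in \cite{HKKP}. Lotay and Oliveira \cite{LO} constructed such a flow for almost calibrated circle-invariant surfaces. To our knowledge, no unique global continuation was known for arbitrary exact Lagrangians in dimension $n\ge2$, even in the cotangent bundle of a flat torus. We do not describe the singularities themselves. Between the first singular time and $T$ we do not claim that $M(F_t)$ is rectifiable or that it supports a Brakke flow, and Joyce's conjectures on the form of the surgeries are not addressed.

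The construction starts from the index inequality behind the uniqueness theorem of \cite{TY}: the angles of two graded Lagrangians bound the degree of an intersection point. We use this inequality in place of the maximum principle. Smooth local subsolutions generate a $t$-structure on sheaves over space-time, and truncation in it plays the role of Perron's method \cite{CIL}. The generators are a second order, graded version of the lenses by which Guillermou and Viterbo \cite{GV} detect the microsupport. The proof of Theorem \ref{thm3} has two further ingredients. One is a sheaf version of the two-point estimates of Ishii--Lions \cite{IL} and Andrews--Clutterbuck \cite{AC}. The other is that shifting a complex adds $\pi$ to its angle, which forces the non-graphical part of a solution to decay. We combine them in an improvement of flatness, in the spirit of \cite{Sa}.

In \S2 we collect the facts about sheaves that are needed. Weak solutions are defined in \S3, where Theorem \ref{thm1} is proved. The local calculations are in \S4. Parts (a) and (b) of Theorem \ref{thm2} are proved in \S5, and the two-point estimate and part (c) in \S6. The proof of Theorem \ref{thm3} occupies \S7.

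\section{Review of exact Lagrangians and sheaves in cotangent bundles}

\subsection{The angle and the flow}
For a quadratic form $H$ on $\R^n$, let $n_\pm(H)$ be the numbers of its positive and negative eigenvalues, and let $|H|$ be its operator norm. Then
\begin{equation}\label{integral}
\vartheta(H)=\int_\R\Big(n_+(H-b)-\frac n2\Big)\frac{db}{1+b^2}.
\end{equation}
We have $|\vartheta(H)-\vartheta(H')|\le n|H-H'|$, and \eqref{integral} shows that
\begin{equation}\label{codim}
H\le H'\text{ on a subspace of codimension }j\ \Longrightarrow\ \vartheta(H)\le\vartheta(H')+\pi j.
\end{equation}

Let $\lambda=\xi\,dx$ be the Liouville form. Consider Lagrangian immersions $\iota_t:M\to T^*\Sigma$ with $\iota_t^*\lambda=df_t$ and with real-valued angle $\theta$. The \emph{Legendrian lift} is $(\iota_t,f_t):M\to T^*\Sigma\times\R$, and the \emph{velocity} is the function $V=\partial_tf-\lambda(\partial_t\iota)$. Along the flow one has $\partial_t\iota^*\lambda=d(\lambda(\partial_t\iota)+\theta)$ by \cite[\S4]{STW}. After normalizing the primitives, the flow is thus the equation
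\[V=\theta.\]

\subsection{The Tamarkin category}
We refer to \cite{KS,T,GS,G}. Coefficients are in $\kk=\Z/2$. A sheaf is an object of the unbounded derived category, and all functors are derived. For the microsupport $\msup$ in this setting see \cite{RS,G}. The symbol $\varinjlim$ denotes the homotopy colimit of a sequence. It is the usual colimit for ordinary sheaves, and it is preserved by triangulated functors that preserve direct sums.

Let $X$ be a manifold. Let $a$ be the last coordinate on $X\times\R$ and $\varsigma$ its dual coordinate. For continuous functions $\phi\le\phi'$ on $X$ put
\[E_\phi=\kk_{\{a\ge\phi\}},\qquad L(\phi,\phi')=\kk_{\{\phi\le a<\phi'\}}[1],\]
so that $L(\phi,\phi')$ is the cone of $E_\phi\to E_{\phi'}$. Let $\star$ be convolution in $a$ with compact supports. The category $\T(X)$ consists of the sheaves $F$ on $X\times\R$ for which $F\star E_0\to F$ is an isomorphism. Equivalently,
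\begin{equation}\label{tam}
\Gamma_c(\{x\}\times(-\infty,a);F)=0\quad\text{for all }(x,a).
\end{equation}
It is triangulated. It is stable under direct sums and the usual truncations, and under $q^*$ and $q_!$ for maps $q$ of the base. If $F\in\T(X)$, then $\msup(F)\subset\{\varsigma\ge0\}$ and $\Hom(F,G\star E_0)=\Hom(F,G)$ for every sheaf $G$.

We write $F+\phi$ for $F\star E_\phi$, which is the vertical translate of $F$ by $\phi$. For $\phi\le\phi'$ there is a \emph{canonical morphism} $F+\phi\to F+\phi'$, natural in $F$, with cone $F\star L(\phi,\phi')$. It is denoted by $\can_c$ when $\phi'-\phi$ is a constant $c$. If $\phi_i\uparrow\phi$, then $F+\phi=\varinjlim(F+\phi_i)$. We use the same letter for a morphism and its translates.

An \emph{$\eps$-interleaving} is a pair of morphisms $F-\eps\to G$ and $G-\eps\to F$ whose two composites are $\can_{2\eps}$. The infimum of such $\eps$ is $\dist(F,G)$, compare \cite{AI,GV}. An object is \emph{$c$-torsion} if $\can_c$ vanishes on it. The long exact sequences for $\Hom$ give two standard facts. An extension of a $c$-torsion object by a $c'$-torsion object is $(c+c')$-torsion. If $F\to G$ has a $c$-torsion cone, then $\dist(F,G)\le2c$.

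A morphism $f$ is called \emph{essential} if $\can_cf\ne0$ for all $c\ge0$.

\begin{lem}\label{ess}
Let $X$ be connected, and consider objects at finite distance from $E_0$. Composites of essential morphisms between such objects are essential, and so are their restrictions to connected submanifolds. If $G,G'$ are $\eps$- and $\eps'$-interleaved with $E_\phi,E_{\phi'}$, then any two essential morphisms $f,f':G\to G'$ satisfy $\can_{2\eps+2\eps'}(f-f')=0$.
\end{lem}

\begin{proof}
An epigraph over $X$ is connected, so a morphism between two sheaves of the form $E_\psi$ is either zero or canonical. Let $\bar f$ be the composite $E_{\phi-\eps}\to G\to G'\to E_{\phi'+\eps'}$. Composing $\bar f$ with the other halves of the interleavings gives $\can_{2\eps+2\eps'}f$. Hence $f$ is essential if and only if $\bar f$ is canonical, and all the assertions follow.
\end{proof}

\subsection{The sheaf of a Lagrangian}
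For $F\in\T(\Sigma)$, let $M(F)$ be the closure of the set of $(x,\xi)$ such that $da-\xi\,dx$ belongs to $\msup(F)$ at some point $(x,a)$.

Consider an exact Lagrangian immersion of a closed manifold $M$ whose Legendrian lift is embedded. A \emph{brane} on it is a sheaf $P$ that vanishes for $a\ll0$, whose microsupport off the zero section consists of the positive multiples of $da-\xi(p)dx$ at $(x(p),f(p))$ for $p\in M$, and that is simple in the sense of \cite[\S7.5]{KS}. It belongs to $\T(\Sigma)$.

Simplicity means the following. Let $\phi$ have the $1$-jet $(x(p),\xi(p),f(p))$, and let the graph of $d\phi$ be transverse to $M$ at $p$. Then the Morse group $(\Gamma_{\{a\ge\phi\}}P)_{(x(p),f(p))}$ is $\kk[-j]$ for an integer $j=j(p,\phi)$. By \cite[\S7.5]{KS}, $j$ varies with $(p,\phi)$ as a Maslov index. In other words, $P$ selects a continuous real-valued angle $\theta$ on $M$ such that
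\begin{equation}\label{maslov}
j(p,\phi)=n_-(H-\nabla^2\phi)-m
\end{equation}
whenever $T_pM$ is the graph of $H$ and $\theta(p)=\vartheta(H)+\pi m$. If $T_pM$ is not a graph, \eqref{maslov} holds for every $(H,m)$ such that $(\operatorname{graph}H,\vartheta(H)+\pi m)$ is close enough to $(T_pM,\theta(p))$. For example, $E_v[m]$ is a brane with angle $\vartheta(\nabla^2v)+\pi m$.

We use two quantization theorems.
\begin{enumerate}[(Q1)]
\item A closed connected embedded exact Lagrangian with a primitive carries a unique brane $P$ that equals $\kk$ for $a\gg0$, and $P$ is cohomologically bounded \cite{G,V}, see also \cite[\S5]{GV}. For large $R$ the morphism $P\to P_{\{a\ge R\}}=E_R$ has a compactly supported, hence torsion, cone. So $\dist(P,E_0)<\infty$.
\item A brane extends along any isotopy of embedded Legendrians \cite{GKS}. The result is an object $P\in\T(\Sigma\times\R_t)$ whose slices $P_t$ are branes with continuously varying angle, and whose microsupport off the zero section consists of the positive multiples of $da-\xi\,dx-V\,dt$.
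\end{enumerate}
We call an object as in (Q2) a \emph{smooth family}.

\section{Weak solutions of the generalized mean curvature flow}

For a sheaf $F$ over $\Sigma\times\R_t$, we denote its slice at time $t$ by $F_t$. Its restrictions to time intervals, extended by zero, are denoted by $F_{\ge s}$, $F_{>s}$, $F_{[s,s')}$, and so on.

\subsection{Subsolutions and supersolutions}
A \emph{pre-aisle} is a class of sheaves closed under isomorphisms, direct sums, extensions and the shift $[1]$. It is then closed under cones and $\varinjlim$. The preimage of a pre-aisle under a triangulated functor that preserves direct sums is a pre-aisle.

Let $\langle S\rangle$ be the smallest pre-aisle containing a set $S$. Let $\langle S\rangle^\perp$ be the class of all $G$ with $\Hom(A,G)=0$ for every $A\in\langle S\rangle$. By \cite[Proposition 3.2]{AJS} these classes define a $t$-structure: every sheaf $F$ lies in a triangle
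\begin{equation}\label{trunc}
A\to F\to G\to A[1],\qquad A\in\langle S\rangle,\quad G\in\langle S\rangle^\perp.
\end{equation}
In particular $\langle S\rangle$ is the left orthogonal of $\langle S\rangle^\perp$, and it is closed under direct summands.

A \emph{lens} on a manifold is a pair of continuous functions $\phi\le\phi'$ whose difference has compact support and which are smooth near that support. We call it the support of the lens, and put $\phi_s=(1-s)\phi+s\phi'$. The sheaf $L(\phi,\phi')$ depends only on the values of the functions on the support, so they may be taken to be smooth everywhere. For $m\in\Z$, an \emph{$m$-lens} is a lens on $\Sigma\times\R$ such that, on its support,
\begin{equation}\label{mlens}
\partial_t\phi_s<\vartheta(\nabla^2\phi_s)+\pi m\qquad\text{for all }s\in[0,1].
\end{equation}
Here and below $\nabla^2$ is the Hessian in the space variables.

\begin{dfn}\label{weak}
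Let $\A\subset\T(\Sigma\times\R)$ be the smallest pre-aisle that contains $L(\phi,\phi')[m]$ for every $m$ and every $m$-lens. Its objects are called \emph{subsolutions}. An object $G\in\T(\Sigma\times\R)$ is a \emph{supersolution} if $G[1]\in\A^\perp$. A \emph{weak solution starting at $t_0$} is a subsolution $F$ supported in $\{t\ge t_0\}$ such that $F_{>t_0}$ is a supersolution. Its initial value is $F_{t_0}$.
\end{dfn}

The next lemma, which is modelled on \cite[\S3]{GV}, makes the supersolution condition concrete.

\begin{lem}\label{dual}
For a lens $(\phi,\phi')$, a sheaf $G$ and an integer $j_0$, the following are equivalent.
\begin{enumerate}[\rm(i)]
\item $\Hom(\kk_{\{\phi+c\le a<\phi'+c\}},G[j])=0$ for all $c\in\R$ and $j\le j_0$.
\item $H^j_c(\{\phi+c<a\le\phi'+c\};G)=0$ for all $c\in\R$ and $j\le j_0$.
\end{enumerate}
\end{lem}

\begin{proof}
These are the relative cohomology groups of $G$ for the pair of open, respectively closed, subgraphs of $\phi'+c$ and $\phi+c$. In either family, restriction to a strictly smaller value of $c$ factors through the other family. The group in (ii) is the direct limit of the same groups for $c'\downarrow c$. So (i) implies (ii). The complex in (i) is the homotopy limit of the same complexes for $c'\uparrow c$. So (ii) implies (i), by the Milnor sequence.
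\end{proof}

Thus $G$ is a supersolution exactly when $H_c^j(\{\phi<a\le\phi'\};G)=0$ for all $m$-lenses and all $j\le-m$. For $G=E_v$ and $j=m=0$, this says that a strict subsolution which is pushed upwards cannot begin to cross $v$. That is the usual viscosity test. The other degrees test saddle points.

\begin{lem}\label{elem}
Let $A\in\A$, $G\in\A^\perp$ and $s\in\R$.
\begin{enumerate}[\rm(a)]
\item If $h$ is smooth and $\partial_th+n|\nabla^2h|\le\pi k$ with $k\in\Z$, then $(A+h)[k]\in\A$.
\item $A_{\ge s}$ and $A_{<s}$ belong to $\A$.
\item $G_{>s}\in\A^\perp$.
\item Let $P\in\T(\Sigma\times\R)$. Suppose that $P\star L(h,h')[m]\in\A$ for every $m$ and every $m$-lens consisting of functions of $t$ alone. Then $P_{\ge s}\in\A$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Adding $h$ turns $m$-lenses into $(m+k)$-lenses.

(b) Let $g(t)$ be smooth and nonincreasing, with zero set $[s,\infty)$. Then $A_{\ge s}=\varinjlim(A+ig)$, and (a) applies. It suffices to check the second claim on generators. Let $\chi_i(t)$ be nonincreasing cutoff functions that increase with $i$ to the indicator of $(-\infty,s)$. If $(\phi,\phi')$ is an $m$-lens, so is $(\phi,\phi+\chi_i(\phi'-\phi))$. The colimit of the corresponding sheaves is $L(\phi,\phi')_{<s}$.

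(c) By (b) and adjunction, $\Gamma_{\{t\ge s+1/i\}}G\in\A^\perp$. The colimit of these sheaves is $G_{>s}$, as one sees on stalks. By Lemma \ref{dual}, $\A^\perp$ is closed under $\varinjlim$.

(d) Take $s=0$. Let $h,h'$ be affine functions of $t$ with slopes less than $\pi m$, such that $h<h'$ on $[0,\infty)$. Let $\chi$ be a nondecreasing cutoff that equals $1$ on $[0,\infty)$ and is supported where $h<h'$. Let $\chi_i$ be nonincreasing cutoffs that equal $1$ on $(-\infty,i]$ and vanish on $[i+1,\infty)$. Then
\[\big(h'-\chi(h'-h),\ h+\chi_i(h'-h)\big)\]
is an $m$-lens. By (b) and a passage to the colimit, $(P\star L(h,h')[m])_{\ge0}\in\A$.

Put $h=-2\pi t-1$. Taking $m=-1$ and $h'=h+i$, and letting $i\to\infty$, gives $(P+h)_{\ge0}\in\A$. Taking $m=0$ and $h'=-t/i$ now shows that the extension $(P-t/i)_{\ge0}$ is in $\A$. Let $i\to\infty$ once more.
\end{proof}

\begin{pro}[Comparison]\label{comp}
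Let $A$ be a subsolution. Let $G$ be supported in $\{t\ge t_0\}$, with $G_{>t_0}$ a supersolution. Then
\[\Hom(A,G[i])\to\Hom(A_{t_0},G_{t_0}[i])\]
is bijective for $i=0$ and injective for $i=1$.
\end{pro}

\begin{proof}
Apply $\Hom(A,\cdot)$ to the triangle $G_{>t_0}\to G\to G_{\{t=t_0\}}\to$, and use that $\Hom(A,G_{>t_0}[i])=0$ for $i\le1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
We first find a subsolution with initial value $F_0$. Suppose that the cohomology of $F_0$ vanishes above degree $m_0\ge0$. Then $F_0$ lies in the pre-aisle generated by the sheaves $\kk_{U\times(b,c)}[-m_0]$ with $U\subset\Sigma$ open. Write $U=\{\chi>0\}$ with $\chi\ge0$ smooth. Then
\[\kk_{U\times(b,c)}\star E_0=\kk_{U\times[c,\infty)}[-1]=\varinjlim L(c,c+i\chi)[-2].\]
So $F_0=F_0\star E_0$ lies in the pre-aisle generated by the $E_\phi[-m_0-2]$ with $\phi\in C^\infty(\Sigma)$. Let $C=\pi(m_0+2+n/2)$. Since $|\vartheta|<n\pi/2$, Lemma \ref{elem}(d) applies to $E_{\phi-Ct}[-m_0-2]$. Hence
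\[A':=(F_0-Ct)_{\ge0}\in\A,\]
where $F_0$ has been pulled back to $\Sigma\times\R$.

Let $I$ be the sheaf $F_0$ placed on the slice $\{t=0\}$, and let $A\to I\to G\to$ be its triangle \eqref{trunc} for $\A$. We claim that $A$ is the required solution.

The morphism $A\to I$ is universal among morphisms from $\A$ to $I$, and it factors through $A_{\ge0}\in\A$. So $A$ is a summand of $A_{\ge0}$. Therefore $A$ and $G$ are supported in $\{t\ge0\}$.

The composite $A'\to I\to G$ vanishes, and $A'\to I$ is an isomorphism at $t=0$. So $I\to G$ vanishes at $t=0$, and it lifts to $G_{>0}\in\A^\perp$. By the universal property of $I\to G$, the sheaf $G$ is a summand of $G_{>0}$. Thus $G_0=0$. It follows that $A_0\cong F_0$ and $A_{>0}[1]\cong G\in\A^\perp$, which proves the claim.

By Proposition \ref{comp}, a morphism between initial values extends uniquely to the weak solutions. This gives uniqueness and functoriality. By Lemma \ref{elem}, $F_{\ge s}$ is a weak solution starting at $s$, for every $s\ge0$. Translates of weak solutions by constants are weak solutions. So the two morphisms of an interleaving at time $s$ extend to $t\ge s$, and their composites are canonical by uniqueness. \qed

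\section{Direct images of lenses and the Lagrangian angle}

\subsection{Localization}
Let $Y$ be a Riemannian manifold, and let $\psi$ be a continuous function that is smooth near $y\in Y$. A lens $(\psi',\psi'')$ is \emph{near $(\psi,y)$} if $\psi'-\psi$ and $\psi''-\psi$ are smooth and small in $C^2(Y)$, and its support lies in a small neighborhood of $y$. Let $\B\subset\T(Y)$ be a pre-aisle that is invariant under translation by constants. We call $(\psi,y)$ \emph{good} for $\B$ if $L(\psi',\psi'')\in\B$ for every lens sufficiently near $(\psi,y)$. This depends only on the germ of $\psi$ at $y$.

\begin{lem}\label{loc}
\begin{enumerate}[\rm(a)]
\item Let $(\phi,\phi')$ be a lens such that $(\phi_s,y)$ is good for all $s\in[0,1]$ and all $y$ in its support. Then $L(\phi,\phi')\in\B$.
\item If $(\psi-\eps|\cdot-y|^2,y)$ is good for some $\eps>0$ and some local coordinates, then $(\psi,y)$ is good.
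\end{enumerate}
\end{lem}

\begin{proof}
(a) By compactness, the required nearness is uniform in $(s,y)$. Write $\phi'-\phi=\sum\chi_i$, where the finitely many $\chi_i\ge0$ have small supports. Pass from $\phi$ to $\phi'$ by adding the functions $\chi_i/N$ in cyclic order, $N$ times each. For large $N$ the sheaf of each step is in $\B$, and $L(\phi,\phi')$ is an iterated extension of these sheaves.

(b) Let $B$ be a small closed coordinate ball about $y$, and let $(\psi',\psi'')$ be a lens near $(\psi,y)$ with support in $B$. For $b\in B$ put $\psi'_b=\psi'-\eps|\cdot-b|^2$, and define $\psi''_b$ likewise. By hypothesis, the set $S$ of all translates of the sheaves $L(\psi_b',\psi_b'')$ is contained in $\B$. Let $G\in\langle S\rangle^\perp$ and set
\[Z=\{(b,y',a)\in B\times B\times\R:\ \psi'_b(y')<a\le\psi''_b(y')\}.\]
Project $Z$ to $b$. By proper base change and Lemma \ref{dual}, $H^j_c(Z;G)=0$ for $j\le-1$.

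Now project to $(y',a)$. The set $\{b\in B:a\le\psi'_b(y')\}$ is compact and convex, and it is nonempty exactly when $a\le\psi'(y')$. The same holds for $\psi''$. So the direct image of $\kk_Z$ is $\kk_{\{\psi'<a\le\psi''\}}$, and
\[H^j_c(\{\psi'<a\le\psi''\};G)=H^j_c(Z;G)=0\qquad(j\le-1).\]
This also holds for the translates of $G$. By Lemma \ref{dual}, $L(\psi',\psi'')$ is left orthogonal to $\langle S\rangle^\perp$. Hence it lies in $\langle S\rangle\subset\B$.
\end{proof}

\subsection{Critical values}
Let $P$ be a smooth family, with space variable $z$. Let $B$ be either $\R_t$ or $\Sigma_x\times\R_t$, let $Y=B\times\Sigma_z$, and let $q:Y\to B$ be the projection. We pull $P$ back to $Y$. Let $\psi$ be smooth near $y=(b,z)$. At the time given by $b$, finitely many points $p_1,\dots,p_l\in M$ map to $(z,-d_z\psi(y))$, possibly none.

We call $(\psi,y)$ \emph{transverse} if the graph of $-d_z\psi(b,\cdot)$ is transverse to $M$ at each $p_i$. This can be arranged by subtracting $\eps|\cdot-y|^2$, for all but finitely many $\eps$. In the transverse case the intersection point $p_i$ depends smoothly on $b$. Evaluating $f+\psi$ at it defines the \emph{critical value} $\phi_i$ near $b$, and
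\begin{equation}\label{crit}
d\phi_i=V\,dt+d_b\psi.
\end{equation}
Let $j_i=j(p_i,\phi_i(b)-\psi(b,\cdot))$.

\begin{lem}\label{morse}
If $(\psi,y)$ is transverse and $(\psi',\psi'')$ is sufficiently near $(\psi,y)$, then
\[q_!(P\star L(\psi',\psi''))\cong\bigoplus_iL(\phi_i',\phi_i'')[-j_i].\]
Here $\phi'_i,\phi''_i$ are the critical values for $\psi',\psi''$. They form a lens that is as near $(\phi_i,b)$ as we wish.
\end{lem}

\begin{proof}
Along the segment from $\psi'$ to $\psi''$, the derivative of a critical value is a value of $\psi''-\psi'\ge0$. Together with \eqref{crit} and the implicit function theorem, this gives the last assertion.

Let $W=q_!(P\star L(\psi',\psi''))[-1]$. The sheaf $P\star L(\psi',\psi'')$ is the cone of $P+\psi'\to P+\psi''$, and it vanishes off the support of the lens. We apply the triangle inequality for $\msup$ and the estimate for proper direct images \cite[Proposition 5.4.4]{KS}. They show that the nonzero covectors of $\msup(W)$ are upward conormals to the graphs of $\phi_i'$ and $\phi_i''$. So $W$ is locally constant off these graphs.

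The numbers $\phi_i(b)$ are distinct, because the Legendrian is embedded. Also $W$ is $c$-torsion for every $c>\max(\psi''-\psi')$, which is small. Hence $W$ vanishes outside the thin sets $\{\phi_i'\le a\le\phi_i''\}$. Since $W=\varinjlim(W-1/k)$, it vanishes on $\{a=\phi_i''\}$ too.

Where $\phi_i'<\phi_i''$, the microsupport bound shows that $W$ is locally constant on $\{\phi_i'\le a<\phi_i''\}$. Its stalk there is its Morse group in the $a$ direction at the level $\phi_i'$. By proper base change, this is the Morse group of $P+\psi'$ at its only critical point on that level, which is $\kk[-j_i]$. Finally, a local system of rank one over $\Z/2$ is trivial.
\end{proof}

\subsection{The angle of a critical value}
For a quadratic form $Q(X,Z)$ on $\R^n\oplus\R^k$, extend \eqref{integral} by
\[\Theta(Q)=\int_\R\Big(n_+(Q-b|X|^2)-\frac n2\Big)\frac{db}{1+b^2}.\]
This is monotone in $Q$. Restriction to a subspace of codimension $j$ that surjects onto $\R^n$ lowers it by an amount in $[0,\pi j]$. Suppose that $Q(0,\cdot)$ is nondegenerate, and let $R(X)$ be the critical value of $Q(X,\cdot)$. Completing the square gives
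\begin{equation}\label{schur}
\Theta(Q)=\vartheta(R)+\pi\,n_+(Q(0,\cdot)).
\end{equation}
The \emph{gain} of a quadratic form $B$ on $\R^n\oplus\R^n$ is
\[\g(B)=\inf_H\big[\Theta\big(H(Z)+B(X,Z)\big)-\vartheta(H)\big],\]
where $H$ runs over all quadratic forms on $\R^n$.

\begin{lem}\label{gain}
\begin{enumerate}[\rm(a)]
\item $\g(B)\ge\vartheta(B)$, where $\vartheta(B)$ is computed on $\R^{2n}$.
\item $|\g(B)-\g(B')|\le2n|B-B'|$.
\item If $B(X,X)\ge0$ for all $X$, then $\g(B)\ge0$.
\item Let $e$ be a unit vector, let $W$ be a quadratic form with $|W|\le1$, and let $\mu\ge0$. If $B(X,Z)\ge W(X)-W(Z)+\mu s^2$ whenever $X-Z=se$, then $\g(B)\ge2\arctan\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $Q=H(Z)+B$. Replacing $H$ by $H-c$ and letting $c\downarrow0$, we may assume that $Q(0,\cdot)$ is nondegenerate, with $j$ positive eigenvalues. Then $H(Z)-R(X)\le-B$ on a subspace of codimension $j$. By \eqref{codim}, $\vartheta(H)-\vartheta(R)\le-\vartheta(B)+\pi j$. Now use \eqref{schur}.

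(b) The function $b\mapsto n_+(Q-b|X|^2)$ is nonincreasing and drops by at most $n$ in total. So $\Theta(Q-c|X|^2)\ge\Theta(Q)-nc$ for $c\ge0$. Absorbing $-c|Z|^2$ into $H$, we get $\g(B-c)\ge\g(B)-2nc$. The claim follows since $\g$ is monotone.

(c) Restrict to the subspace $X=Z$.

(d) By (c) we may assume $\mu>0$. Restricting to $Z=X-se$, we see that it suffices to estimate $\Theta(Q)$ for
\[Q(X,s)=H(X)-2s\langle v,X\rangle+\gamma s^2,\qquad v=(H-W)e,\quad\gamma=\langle v,e\rangle+\mu.\]
Decreasing $\mu$ slightly, we may assume $\gamma\ne0$. Restriction to $s=0$ shows that $\omega:=\Theta(Q)-\vartheta(H)$ lies in $[0,\pi]$. If $v=0$ then $\omega=\pi$. Otherwise $R=H-vv^T/\gamma$, and
\[\det(1+\ii R)=\frac w\gamma\det(1+\ii H),\qquad w=\gamma-\ii\,v^T(1+\ii H)^{-1}v.\]
So $\omega\equiv\arg w$ modulo $\pi$. Since $\operatorname{Im}w=-v^T(1+H^2)^{-1}v<0$, we get $\omega=\pi+\arg w$ with $\arg w\in(-\pi,0)$.

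Put $\zeta=(1+\ii W)e$ and let $U$ be the unitary matrix $(1-\ii H)(1+\ii H)^{-1}$. Substituting $\ii v=(1+\ii H)e-\zeta$ and $(1+\ii H)^{-1}=(1+U)/2$ gives
\[w=\mu-\frac{\ii}2|\zeta|^2+\frac{\ii}2\,\zeta^TU\zeta.\]
Thus $w$ lies in the disc with center $\mu-\ii\rho$ and radius $\rho=|\zeta|^2/2\le1$. It follows that $\omega\ge\pi-2\arctan(\rho/\mu)\ge2\arctan\mu$.
\end{proof}

Let $q_1,q_2:\Sigma\times\Sigma\times\R\to\Sigma\times\R$ send $(x,z,t)$ to $(x,t)$ and $(z,t)$.

\begin{pro}\label{push}
Let $P$ be a smooth family, and let $\psi$ be smooth near $y=(x,z,t)$. Suppose that
\begin{equation}\label{pushineq}
V(p)+\partial_t\psi(y)<\theta(p)+\g(\nabla^2\psi(y))
\end{equation}
for all points $p$ lying over $z$ at time $t$. Then $(\psi,y)$ is good for the pre-aisle $\{C:q_{1!}(q_2^*P\star C)[n]\in\A\}$.
\end{pro}

\begin{proof}
By Lemmas \ref{loc}(b) and \ref{gain}(b), we may assume that $(\psi,y)$ is transverse. Suppose that $T_{p_i}M$ is the graph of $H$ and that $\theta(p_i)=\vartheta(H)+\pi m$. Put $Q=H(Z)+\nabla^2\psi$. In normal coordinates at $x$ and $z$ we see that $\nabla^2\phi_i=R$. By \eqref{maslov}, $n-j_i=m+n_+(Q(0,\cdot))$. So \eqref{schur} gives
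\[\vartheta(\nabla^2\phi_i)+\pi(n-j_i)\ge\theta(p_i)+\g(\nabla^2\psi).\]
By transversality, both sides depend continuously on $(T_{p_i}M,\theta(p_i))$. Hence this inequality also holds if $T_{p_i}M$ is not a graph. By \eqref{crit} and \eqref{pushineq}, the right side exceeds $\partial_t\phi_i$. So the lens $(\phi_i',\phi_i'')$ of Lemma \ref{morse} is an $(n-j_i)$-lens, and the direct image is a sum of generators of $\A$.
\end{proof}

\section{Smooth solutions as weak solutions}

\subsection{Sup-convolution}
Let $d=d(x,z)$ be the Riemannian distance. Let $\Delta\subset\Sigma\times\Sigma$ be the diagonal and $\jmath$ the inclusion of its complement. A \emph{kernel} is a locally Lipschitz function $\psi(x,z,t)$ that is smooth off $\Delta$. For $A\in\T(\Sigma\times\R)$ put
\[K_\psi A=q_{1!}(q_2^*A+\psi)[n],\qquad D_\psi A=q_{1!}\big((q_2^*A+\psi)\otimes\jmath_*\kk\big)[n].\]
The functor $K_\psi$ is the sheaf version of $u\mapsto\sup_z(u(z)+\psi(\cdot,z))$. The Gysin triangle $\kk_\Delta\to\kk[n]\to\jmath_*\kk[n]\to$ induces a natural triangle
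\begin{equation}\label{gysin}
A+\psi|_\Delta\longrightarrow K_\psi A\longrightarrow D_\psi A\overset{\partial}\longrightarrow(A+\psi|_\Delta)[1].
\end{equation}
These functors preserve direct sums and commute with restriction in time. We use the same notation on a single time slice.

Fix $r_0>0$ less than half the injectivity radius, and let $0<r\le r_0$. A \emph{profile of radius $r$} is a smooth concave nondecreasing function $k$ on $[0,\infty)$ with $k(0)=0$ that is constant on $[r,\infty)$. Its \emph{size} is $\sup sk'(s)$. Let $\chi$ be a nonincreasing cutoff that equals $1$ near $0$ and vanishes on $[r,\infty)$. Then
\[\ell_N(s)=\int_0^s\frac{N\chi(s')}{1+Ns'}\,ds'\]
is a profile of size at most $1$.

Suppose $0<d(x,z)\le r_0$. Identify $T_x\Sigma$ with $T_z\Sigma$ by parallel transport, and let $e$ be the unit tangent of the minimizing geodesic. By the second variation formula, the Hessian of a function $\kappa(d)$, evaluated on a vector $(X,Z)$ with $X-Z=se$, is $\kappa''s^2+O(d|\kappa'||Z|^2)$. So Lemma \ref{gain} gives a constant $C_0=C_0(\Sigma,\sigma)$ such that, for nondecreasing $\kappa$,
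\begin{equation}\label{g1}
\g(-\nabla^2\kappa(d))\ge-C_0\,d\,\kappa'.
\end{equation}
If moreover $\kappa$ is concave and $w$ is a function on $\Sigma$ with $|\nabla^2w|\le1$, then
\begin{equation}\label{g2}
\g\big(\nabla^2[w(x)-w(z)-\kappa(d)]\big)\ge2\arctan(-\kappa'')-C_0\,d\,\big(\kappa'+\max|\nabla^3w|\big).
\end{equation}

We call $A$ \emph{tame} if it has compact support and $\msup(A)\subset\{|\xi|\le C\varsigma\}$ for some $C$, where $\xi$ is the component along $\Sigma$.

\begin{lem}\label{steep}
Let $A$ be tame, let $\psi$ be a kernel, and let $c,R>0$. Then for all large $N$, the sheaf $D_{\psi-c\ell_N(d)}A$ vanishes on $\{a>-R\}$. The same holds on a single time slice.
\end{lem}

\begin{proof}
Let $W=q_2^*A+\psi-c\ell_N(d)$. The pair $(\Sigma\times\Sigma,\Delta)$ is locally trivial over the second factor, and vertical translation is a homeomorphism over the base. Hence $W\otimes\jmath_*\kk\cong\jmath_*\jmath^*W$.

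On the part of the support of $W$ where $a>-R$, the function $\ell_N(d)$ is bounded independently of $N$. So $d\le C/N$ and $\ell_N'(d)\ge N/C$ there. Use polar coordinates for $z$ about $x$. For large $N$, the radial component of any covector of $\msup(\jmath^*W)$ over $\{a>-R\}$ is at least $\varsigma(c\ell_N'-C')\ge0$. By the microlocal cut-off lemma \cite[Proposition 5.2.3]{KS}, sections over $\{0<d<r_0\}$ restrict isomorphically to $\{r_0/2<d<r_0\}$, locally in the remaining variables. The sheaf vanishes for $d>r_0/2$. So the direct image of $\jmath^*W$ under $q_1\jmath$ vanishes on $\{a>-R\}$.
\end{proof}

\begin{pro}\label{smooth}
Let $P$ be a smooth family. If $V\le\theta$ for $t\ge t_0$, then $P_{\ge t_0}$ is a subsolution. If $V\ge\theta$ for $t\ge t_0$, then $P_{>t_0}$ is a supersolution.
\end{pro}

\begin{proof}
It suffices to treat $P\mp(t-t_0)/i$ for all $i$. In the first case we can then take the colimit. In the second case we use that an $m$-lens remains one after adding $(t-t_0)/i$, for large $i$. So we may assume that the inequality is strict. Adding a function of $t$ that vanishes for $t\ge t_0$, we may then assume that it holds for all $t$.

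Suppose $V\le\theta$. By Lemma \ref{elem}(d), we must show that $A=P\star L(h,h')[m]$ is in $\A$ for every $m$-lens $(h,h')$ of functions of $t$. This sheaf is tame. Choose $c>0$ such that $\partial_th_s+C_0c<\pi m$ on the support of the lens, and put $\psi=-c\ell_N(d)$. For large $N$, the supports of $D_\psi A$ and $A$ are disjoint by Lemma \ref{steep}. So $\partial=0$ in \eqref{gysin}, and $A$ is a summand of
\[K_\psi A=\varinjlim K_{\psi_i}A,\qquad\psi_i=-c\,\ell_N\big(\sqrt{d^2+i^{-2}}\big).\]
The $\psi_i$ are smooth, and $\g(\nabla^2\psi_i)\ge-C_0c$ everywhere by \eqref{g1}. Also
\[K_{\psi_i}A=q_{1!}\big(q_2^*P[m]\star L(\psi_i+h,\psi_i+h')\big)[n].\]
This is in $\A$ by Proposition \ref{push} for $P[m]$ and Lemma \ref{loc}(a). Hence $A\in\A$.

Suppose $V\ge\theta$. By Lemma \ref{elem}(c) it suffices to show that $P$ is a supersolution. Fix $m$, and let $\B$ consist of all $C$ with $\Hom(C[m+i],(P+c)[1])=0$ for all $i\ge0$ and $c\in\R$. By Lemma \ref{loc}, we need only show that $(\phi,y)$ is good when $\partial_t\phi<\vartheta(\nabla^2\phi)+\pi m$ at $y$ and $(-\phi,y)$ is transverse, with $B=\R_t$.

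Let $(\phi',\phi'')$ be near $(\phi,y)$. By Lemma \ref{dual}, we must show that
\[\Gamma_c(\{\phi'+c<a\le\phi''+c\};P)=\Gamma_c\big(\{a=c\};P\star L(-\phi'',-\phi')[-1]\big)\]
is concentrated in degrees greater than $-m$. By Lemma \ref{morse}, this complex is a sum of terms
\[\Gamma_c(\{t:g_i'(t)\le c<g_i''(t)\};\kk)[-j_i],\]
where $g_i',g_i''$ are close to the critical value $g_i$ of $f-\phi$. Only the terms with $j_i\le-m$ matter. By \eqref{maslov} and \eqref{codim}, $\theta(p_i)\ge\vartheta(\nabla^2\phi)-\pi j_i$. So for these terms
\[\partial_tg_i=V(p_i)-\partial_t\phi>-\pi(j_i+m)\ge0.\]
Thus $g_i'$ and $g_i''$ are strictly increasing on an interval, and they agree near its ends. The set above is therefore empty or a half-open interval, and the term vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}(a) and (b)}
Let $P$ be a smooth family with $P_0=F_0$. Let $g(t)$ be smooth and nondecreasing, with $g(0)=0$ and $\partial_tg\ge\max|V-\theta|$ for $t\ge0$. By Propositions \ref{smooth} and \ref{comp}, the identity of $F_0$ extends to morphisms
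\[(P-g)_{\ge0}\longrightarrow F\longrightarrow(P+g)_{\ge0}.\]
Their composite is canonical by uniqueness. So is the composite $F-2g\to(P-g)_{\ge0}\to F$, because $F-2g\in\A$. Hence $F_t$ and $P_t$ are $g(t)$-interleaved.

For (a), suppose that the classical flow is smooth with embedded lift on $[0,t_1]$, and hence for slightly longer. By (Q2) there is a smooth family $P$ that follows it on this longer interval. We can take $g=0$ on $[0,t_1]$, and we get $F_t\cong P_t$ there.

For (b), let $P$ be constant in time and let $g=t\max|\theta|$. This gives the estimate for $s=0$. The general case follows from Theorem \ref{thm1}. \qed

\begin{rem}
The equation also holds locally. Suppose that a weak solution $F$ agrees with $E_v[m]$, up to extension by constant sheaves, near a point of the graph of a smooth function $v$ at a positive time. Then $\partial_tv=\vartheta(\nabla^2v)+\pi m$ at that point.

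To see this, let $\chi$ be a bump function with maximum $2$ and small support, and let $c>0$ be small. Constant sheaves do not contribute to the groups below. If $\partial_tv$ were smaller, the $m$-lens $(v-c,v-c+c\chi)$ would give a nonzero group $H_c^{-m}$ in Lemma \ref{dual}. If it were larger, we could extend $v$ so that this strict inequality holds everywhere, first on the time slice and then by adding a function of $t$. With $L=L(v+c-c\chi,v+c)$, Proposition \ref{smooth} would give $L[m]\in\A^\perp$. But $\Hom(F,L[m])=\Hom(E_v,L)\ne0$.
\end{rem}

\section{The two-point estimate}

Let $\psi$ be a kernel on a time slice with $\psi|_\Delta=-\eta$, where $\eta\ge0$ is a constant. We say that $G\in\T(\Sigma)$ \emph{has modulus $\psi$} if $\can_\eta:G-\eta\to G$ factors through $G-\eta\to K_\psi G$. Equivalently, the \emph{obstruction}
\[\can_\eta\partial:D_\psi G\to G[1]\]
vanishes. This is the sheaf version of the inequality $u(z)+\psi(x,z)\le u(x)$.

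\begin{lem}\label{init}
Let $G$ be $\eps$-interleaved with $E_w$, where $w$ is smooth. Let $\kappa\ge2\eps$ be a kernel with $\kappa|_\Delta=2\eps$. Then $G$ has modulus $w(x)-w(z)-\kappa$.
\end{lem}

\begin{proof}
Let $\psi=w(x)-w(z)-\kappa+2\eps$. The morphism $E_w\to K_\psi E_w$ has the left inverse
\[K_\psi E_w\to K_{w(x)-w(z)}E_w=E_w\otimes\Gamma(\Sigma;\kk)[n]\to E_w.\]
So $\partial=0$ for $E_w$. The morphism $\can_{2\eps}$ of $G$ factors through a translate of $E_w$. By naturality of $\partial$, we get $\can_{2\eps}\partial=0$ for $G$.
\end{proof}

A kernel $\psi$ is \emph{admissible} on an open interval $I$ if there are $c,r>0$ such that
\begin{equation}\label{adm}
\partial_t\psi<\g\big(\nabla^2(\psi-k(d))\big)\qquad(x\ne z,\ t\in I)
\end{equation}
for every profile $k$ of radius $r$ and size at most $c$.

\begin{pro}\label{two}
Let $F$ be a weak solution starting at $t_0$. Let $\psi$ be admissible on an open interval $I\supset[t_0,t_1]$, and suppose that $\psi|_\Delta=-\eta(t)$ with $\eta\ge0$ on $[t_0,t_1)$. If $F_t$ has modulus $\psi(\cdot,\cdot,t)$ for $t=t_0$, then it does so for all $t\in[t_0,t_1)$.
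\end{pro}

\begin{proof}
We claim that
\begin{equation}\label{claim}
(D_\psi A)_{[t_0,t_1)}\in\A\qquad\text{for all }A\in\A.
\end{equation}
Granting this, the obstructions at the various times are the slices of one morphism $(D_\psi F)_{[t_0,t_1)}\to F[1]$. It vanishes at $t_0$, so it vanishes by Proposition \ref{comp}. This proves the proposition.

It suffices to prove \eqref{claim} for a generator $A=L(v,v')[m]$. By Lemma \ref{loc}(a) we may assume that the lens has small support. If its time support misses $[t_0,t_1]$ there is nothing to prove, so assume that it lies in $I$. By Lemma \ref{elem}(b), it is enough to show that $D_\psi A\in\A$.

Let $k=c\ell_N$. The sheaf $A$ is tame and $D_\psi A$ has compact support. By Lemma \ref{steep}, the morphism $D_{\psi-k(d)}A\to D_\psi A$ is zero for large $N$. So $D_\psi A$ is a summand of its cone. Since $L(\psi-k(d),\psi)$ has zero stalks over $\Delta$, this cone is
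\[q_{1!}\big(q_2^*A\star L(\psi-k(d),\psi)\big)[n].\]
It remains to show that $L(\psi-k(d),\psi)$ lies in the pre-aisle
\[\B=\{C:q_{1!}(q_2^*A\star C)[n]\in\A\}.\]

Let $\beta$ be smooth and concave, with $\beta(s)=s$ for $s\le1$ and $\beta$ constant for $s\ge2$. Put $k_i=\beta(ik)/i$. These profiles agree with $k$ near $0$, have size at most $c$, and decrease to $0$. Thus
\[L(\psi-k(d),\psi)=\varinjlim L(\psi-k(d),\psi-k_i(d)).\]
After a cutoff in time that equals $1$ near the time support of $A$, the pairs on the right are lenses supported off $\Delta$. Near that time support, their interpolants are $\psi-\tilde k(d)$, where $\tilde k$ is a profile of size at most $c$.

We check the hypothesis of Lemma \ref{loc}(a) at a point $(x,z,t)$. If $(z,t)$ is outside the support of $(v,v')$, then every function is good there. Otherwise, $A$ is an extension of the smooth families $E_{v'}[m]$ and $E_v[m+1]$, and both satisfy $V<\theta$ at $(z,t)$. By \eqref{adm}, Proposition \ref{push} applies to both. This proves \eqref{claim}.
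\end{proof}

\subsection{Proof of Theorem \ref{thm2}(c)}
Fix $t_1>0$ and let $c=1/(4C_0)$. Let
\[\psi=-c\,(1+t/t_1)\,\ell_N(d),\qquad t\in I=(-t_1/2,2t_1),\]
with $\ell_N$ of radius $r_0$. We check that $\psi$ is admissible for large $N$. By \eqref{g1}, the right side of \eqref{adm} is at least $-1$. Where $c\ell_N(d)\ge2t_1$, the left side is at most $-2$. Elsewhere $Nd$ is bounded, so $-\ell_N''\ge N^2/C$. There \eqref{g2} makes the right side positive, while $\partial_t\psi\le0$.

Let $\eps>\dist(F_0,E_0)$. By Lemma \ref{init}, the obstruction $\partial:D_\psi F_0\to F_0[1]$ at $t=0$ vanishes on $D_\psi F_0-2\eps$. So it factors through $D_\psi(F_0\star L(-2\eps,0))$. The sheaf $F_0\star L(-2\eps,0)$ is tame, and $F_0$ vanishes for $a\ll0$. By Lemma \ref{steep}, the obstruction is zero for large $N$.

By Proposition \ref{two}, $F_t$ is a summand of $K_\psi F_t$ for $0\le t<t_1$. As in the proof of Proposition \ref{smooth}, $\psi$ is an increasing limit of smooth kernels $\psi_i$ with $|d_x\psi_i|\le2cN$. The direct image estimate gives $\msup(K_{\psi_i}F_t)\subset\{|\xi|\le2cN\varsigma\}$. This closed condition passes to direct sums \cite[\S3]{GV}, and hence to colimits and summands. So $M(F_t)\subset\{|\xi|\le2cN\}$. \qed

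\section{Proof of Theorem \ref{thm3}}

We prove the conclusion of Theorem \ref{thm3} for every weak solution $F$ with $\dist(F_0,E_0)<\infty$. By (Q1) this includes the stated case. In this section $C$ denotes constants that depend only on $(\Sigma,\sigma)$.

\subsection{From a modulus to a graph}
The first lemma extracts a function from a sheaf. It is a version of the graph selector of \cite{G}.

\begin{lem}\label{select}
Let $G\in\T(\Sigma)$ be $\eps$-interleaved with $E_0$ and have modulus $-\kappa$, where $\kappa$ is symmetric. Then there is a function $u:\Sigma\to[-\eps,\eps]$ with $|u(x)-u(z)|\le\kappa(x,z)$ and the following property. For every $z\in\Sigma$ and every continuous $h>\kappa(\cdot,z)$, there are essential morphisms
\[E_{u(z)-h}\longrightarrow G\longrightarrow E_{u(z)+h}.\]
\end{lem}

\begin{proof}
Let $G_z$ be the restriction of $G$ to $\{z\}\times\R$. The composite $\kk_\R\to E_{-\eps}\to G_z$ is a section $s$ of $G_z$. Its germ vanishes for $a<-\eps$ and is nonzero for $a\ge\eps$. Let $u(z)$ be the minimum of its support.

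By \eqref{tam}, $\Gamma((-\infty,b];G_z)$ is the stalk of $G_z$ at $b$. So for $b<u(z)$ the section $s$ vanishes on $(-\infty,b]$, and it factors through an essential morphism $E_b\to G_z$. On the other hand, a linear form that does not vanish on the germ of $s$ at $u(z)$ gives a morphism $G_z\to\kk_{\{u(z)\}}$. This lifts to $G_z\to\kk_{\{u(z)\}}\star E_0=E_{u(z)}$. The lift is nonzero on $s$, so it is essential.

The modulus provides a morphism $K_{-\kappa}G\to G$. It is essential, because a canonical morphism of $G$ factors through it. Since $q_1^!=q_1^*[n]$, it is adjoint to an essential morphism $q_2^*G-\kappa\to q_1^*G$. Restrict the latter to $\Sigma\times\{z\}$ and to $\{z\}\times\Sigma$, and compose with the morphisms above. By Lemma \ref{ess} this gives the required essential morphisms. Restricting to the point $(x,z)$ gives a nonzero morphism $E_{b-\kappa(x,z)}\to E_{u(x)}$ for every $b<u(z)$. Hence $u(z)-u(x)\le\kappa(x,z)$.
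\end{proof}

These morphisms need not form an interleaving. The next lemma shows that they do after the flow has run for a time comparable to $\eps$.

\begin{lem}\label{decay}
Let $w$ be a smooth solution of \eqref{graph} on a neighborhood of $[t_2,t_2+6\eps]$, and put $G_t=F_t-w(\cdot,t)$. Suppose that $G_{t_2}$ is $\eps$-interleaved with $E_0$. Suppose also that there are essential morphisms $E_{b-h}\to G_{t_2}\to E_{b+h}$, where $b\in\R$ and $h\ge0$ is smooth with $n|\nabla^2h|\le\nu$. Then for every $\beta$, the sheaf $G_{t_2+5\eps}$ is $\beta$-interleaved with $E_b$ over the open set $\{h+5\nu\eps<\beta\}$.
\end{lem}

\begin{proof}
Put $\tilde h=h+\nu(t-t_2)$ and $I=[t_2,t_2+6\eps)$. On $I$, the functions $v^\pm=w+b\pm\tilde h$ are a classical supersolution and subsolution of \eqref{graph}. They extend as such to all $t\ge t_2$, if we add suitable functions of $t$ at later times. By Propositions \ref{smooth} and \ref{comp}, the given morphisms extend over $I$ to
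\[E_{v^-}\longrightarrow F\longrightarrow E_{v^+}.\]
Their composite is nonzero, hence canonical.

Let $e:(F-2\tilde h)_I\to F_{\ge t_2}$ be the difference between the composite in the other order and the canonical morphism. By Lemma \ref{ess}, $\can_{4\eps}e=0$ at time $t_2$. Choose a smooth function $\mu(t)\ge0$ with $\mu(t_2)=4\eps$, $\mu(t_2+5\eps)=0$ and $\mu'\ge-1$. The function $f=-2\tilde h-\mu$ satisfies $\partial_tf+n|\nabla^2f|\le1<\pi$. By Lemma \ref{elem}, $(F+f)_I[1]$ is a subsolution. The composite
\[(F+f)_I[1]\longrightarrow(F-2\tilde h)_I[1]\overset{e}\longrightarrow F_{\ge t_2}[1]\]
vanishes at $t_2$, so it vanishes by Proposition \ref{comp}. At time $t_2+5\eps$ the first arrow is the identity, and therefore $e=0$ at that time. Both composites are now canonical. Restricting to $\{\tilde h<\beta\}$ gives the interleaving.
\end{proof}

\begin{lem}\label{glue}
Let $G\in\T(\Sigma)$ and let $u$ be continuous. If every point has a neighborhood over which $G$ and $E_u$ are $\beta$-interleaved, then $\dist(G,E_u)\le C\beta$. If $\dist(G,E_u)=0$, then $G\cong E_u$.
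\end{lem}

\begin{proof}
We may assume $u=0$. The usual truncations $\tau_{<0}G$ and $\tau_{>0}G$ are locally $2\beta$-torsion. Filtering by the skeleta of a fine triangulation shows that they are $2(n+1)\beta$-torsion. So $\dist(G,H)\le C\beta$, where $H$ is the ordinary sheaf $H^0G$.

The sheaf $H$ is locally $\beta$-interleaved with $E_0$. By Lemma \ref{ess}, the local morphisms agree on overlaps after composition with $\can_{2\beta}$. They are morphisms of ordinary sheaves, so they glue to a $3\beta$-interleaving. This proves the first assertion.

Suppose that $\beta$ can be taken arbitrarily small. The two truncations then vanish, because $W=\varinjlim(W-1/i)$ for every $W\in\T(\Sigma)$. For $c>0$, the morphisms $E_{-c}\to H$ and $H-c\to E_0$ obtained from any $\beta\le c/3$ do not depend on the choices, again by Lemma \ref{ess}. Their colimits as $c\downarrow0$ are mutually inverse.
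\end{proof}

\subsection{Approaching the zero section}

\begin{pro}\label{first}
For every sufficiently small $\delta>0$, there are $b\in\R$ and $t\le C\delta^{-1}(1+\dist(F_0,E_0))$ such that $\dist(F_t,E_b)\le3\delta$.
\end{pro}

\begin{proof}
We construct a barrier on $\Sigma\times\Sigma$. Let $\rho$ solve $\operatorname{tr}\nabla^2\rho=-1$ on $\{d>r_0\}$, with boundary value $r_0$. By the Hopf lemma, its derivative in the direction of increasing $d$ is positive on the boundary. Extend $\rho$ smoothly to $\{0<d\le r_0\}$, so that this derivative stays positive and $\rho=d$ for $d\le r_0/2$. Let
\[\kappa_0=1-e^{-\Lambda\rho}.\]
For a large constant $\Lambda>C_0r_0$ we have, on $\{d\ge r_0/2\}$,
\[\operatorname{tr}\nabla^2\kappa_0=\Lambda e^{-\Lambda\rho}\big(\operatorname{tr}\nabla^2\rho-\Lambda|\nabla\rho|^2\big)<0.\]
Apply Lemma \ref{gain}(a) on $\{d\ge r_0/2\}$ and \eqref{g2} on $\{0<d\le r_0/2\}$. We find $c_1>0$ such that, for all small $\delta$,
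\[\g\big(-\nabla^2(\delta\kappa_0+k(d))\big)>c_1\delta\]
for every profile $k$ of radius $r_0/2$ whose size is small compared with $\delta$.

Put $\eps=1+\dist(F_0,E_0)$ and $\kappa=2\eps-c_1\delta t+\delta\kappa_0$. Then $-\kappa$ is admissible. Define $t_2$ by $2\eps-c_1\delta t_2=\delta$. By Lemma \ref{init} and Proposition \ref{two}, $F_{t_2}$ has modulus $-\kappa(\cdot,\cdot,t_2)$, and $\kappa\le2\delta$ at that time. Since $E_0$ is stationary, $F_{t_2}$ is $\eps$-interleaved with $E_0$. Apply Lemmas \ref{select} and \ref{decay} with $w=0$, $h=3\delta$ and $\nu=0$. They give the assertion with $t=t_2+5\eps$.
\end{proof}

\subsection{Improvement of flatness}
Let $\|\cdot\|$ be the norm of $C^{2,\alpha}(\Sigma)$ with $\alpha=1/10$. The linearization of \eqref{graph} at $0$ is the heat equation. The implicit function theorem in parabolic H\"older spaces and the interior Schauder estimates therefore give $\delta_0>0$ with the following properties. Each $w_0$ with $\|w_0\|\le\delta_0$ is the initial value of a classical solution $w$ on $[0,2]$. This solution is smooth for $t>0$, and up to $t=0$ if $w_0$ is smooth. Any two such solutions $w,\tilde w$ satisfy
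\begin{equation}\label{schauder}
|\nabla^2w|\le1,\qquad|\nabla^3w|\le Ct^{-1/2},\qquad\|w(t)-\tilde w(t)\|\le C\|w_0-\tilde w_0\|.
\end{equation}

\begin{pro}\label{improve}
The following holds for all sufficiently small $\eps>0$. Let $w$ be a smooth solution of \eqref{graph} on $[t_0,t_0+2]$ with $\|w(t_0)\|\le\delta_0$, and suppose that $\dist(F_{t_0},E_{w(t_0)})<\eps$. Then there are $t_3\in[t_0,t_0+2\eps^{1/5}]$ and $\tilde u\in C^\infty(\Sigma)$ such that
\[\dist(F_{t_3},E_{w(t_3)+\tilde u})<\eps/2,\qquad\|\tilde u\|\le C\eps^{1/20}.\]
\end{pro}

\begin{proof}
By Theorems \ref{thm1} and \ref{thm2}(a), the sheaf $G_t=F_t-w(t)$ is $\eps$-interleaved with $E_0$ for all $t\in[t_0,t_0+2]$.

Let $\zeta(y)=\exp(-4y/(1-y))$ for $0\le y<1$ and $\zeta(y)=0$ for $y\ge1$. This function is smooth and nonincreasing, and $\zeta''\ge\zeta$. Put
\[r=\eps^{2/5},\qquad t_1=t_0+\eps^{1/5},\qquad s=(t-t_1)/r^2,\]
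\[\kappa=\eps\big(3+s-e^s\zeta(d/r)\big),\qquad\psi=w(x,t)-w(z,t)-\kappa.\]
We check that $\psi$ is admissible for $-1<s<2$, using profiles of radius $r$ and size at most $\eps$. Note that $\eps/r^2=\eps^{1/5}$, and that $|\nabla^3w|\le C\eps^{-1/10}$ at these times.

For $d\ge r$, Lemma \ref{gain}(a) bounds the right side of \eqref{adm} from below by
\[\vartheta(\nabla^2w(x))-\vartheta(\nabla^2w(z))=\partial_t\psi+\eps^{1/5}.\]
For $d\le r$, let $\mu=\eps^{1/5}e^s\zeta''(d/r)\le1$. By \eqref{g2}, the right side of \eqref{adm} is at least $\mu-C\eps^{3/10}$. On the other hand,
\[\partial_t\psi\le C\eps^{3/10}-\eps^{1/5}+\eps^{1/5}e^s\zeta(d/r)\le\mu+C\eps^{3/10}-\eps^{1/5}.\]
So \eqref{adm} holds for small $\eps$.

On the diagonal, $\kappa=\eps(3+s-e^s)$. This equals $2\eps$ at $s=0$ and decreases to a negative value at $s=2$. Put
\[\beta=\eps^{11/10},\qquad\rho=\eps^{1/2},\]
and let $t_2>t_1$ be the time at which $\kappa|_\Delta=\beta$. By Lemma \ref{init} and Proposition \ref{two}, $F_{t_2}$ has modulus $\psi(\cdot,\cdot,t_2)$. That is, $G_{t_2}$ has modulus $-\kappa(\cdot,\cdot,t_2)$, and
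\[\kappa(\cdot,\cdot,t_2)\le\beta+C\eps d/r=\beta(1+Cd/\rho).\]
Let $u$ be the function given by Lemma \ref{select}.

Fix a smooth function $\varrho$ on $\Sigma\times\Sigma$ with $d^2\le\varrho\le Cd^2$. For $z\in\Sigma$ put $h=C\beta(1+\varrho(\cdot,z)/\rho^2)^{1/2}$, with $C$ so large that $h>\kappa(\cdot,z,t_2)$. Then $|\nabla^2h|\le C\beta/\eps$. Let $t_3=t_2+5\eps$, so that $t_3\le t_0+2\eps^{1/5}$. By Lemma \ref{decay}, $G_{t_3}$ is $C\beta$-interleaved with $E_{u(z)}$ over the ball of radius $\rho$ about $z$.

Take a $\rho$-net $\{z_i\}$ and an associated partition of unity $\{\chi_i\}$ at scale $\rho$. Put $\tilde u=\sum u(z_i)\chi_i$. Since $u$ varies by at most $C\beta$ at this scale,
\[|\tilde u|\le\eps,\qquad|\tilde u-u|\le C\beta,\qquad|\nabla^j\tilde u|\le C\beta\rho^{-j}\quad(j=1,2,3).\]
Hence $\|\tilde u\|\le C\beta\rho^{-2-\alpha}=C\eps^{1/20}$. By Lemma \ref{glue}, $\dist(G_{t_3},E_{\tilde u})\le C\beta<\eps/2$.
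\end{proof}

\subsection{Conclusion of the proof}
Fix a small $\eps_0>0$ that depends only on $(\Sigma,\sigma)$. By Proposition \ref{first}, after translating $F$ by a constant we have $\dist(F_{s_0},E_0)<\eps_0$ at some time $s_0$. This time is at most $C(1+\dist(F_0,E_0))$, where the distance is taken before the translation.

Put $\eps_i=2^{-i}\eps_0$ and $w^0=0$. Applying Proposition \ref{improve} repeatedly, we obtain times $s_i$ and smooth solutions $w^i$ on $[s_i,s_i+2]$ such that
\[0\le s_{i+1}-s_i\le2\eps_i^{1/5},\qquad\dist(F_{s_i},E_{w^i(s_i)})<\eps_i.\]
Here $w^{i+1}$ has the initial value $w^i(s_{i+1})+\tilde u_i$. By \eqref{schauder},
\[\|w^{i+1}(t)-w^i(t)\|\le C\eps_i^{1/20}\qquad\text{for }s_{i+1}\le t\le s_0+1.\]
If $\eps_0$ is small, then all $s_i$ are less than $s_0+1$, and the sum of these bounds is less than $\delta_0$. So the induction continues indefinitely.

The functions $w^i(s_0+1)$ converge in $C^{2,\alpha}$ to a function $w^\infty$ with $\|w^\infty\|\le C\eps_0^{1/20}$. Let $u$ be the classical solution with $u(s_0+1)=w^\infty$. By \eqref{schauder}, $w^i(s_0+2)\to u(s_0+2)$. By Theorems \ref{thm1} and \ref{thm2}(a), $\dist(F_{s_0+2},E_{w^i(s_0+2)})<\eps_i$. Lemma \ref{glue} now gives
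\[F_{s_0+2}\cong E_{u(s_0+2)},\]
and $u(s_0+2)$ is smooth.

It remains to follow the small classical solution $u$, compare \cite{STW,JL}. The time-one map of \eqref{graph} acts near $0$ in $C^{2,\alpha}(\Sigma)/\R$. It is differentiable at $0$, and its derivative there is the time-one heat operator, which has spectral radius less than $1$ on this quotient. So for small $\eps_0$, the solution $u$ exists for all later times and decays exponentially modulo constants. The interior estimates give exponential decay of $du$ in every $C^k$ norm. By Theorem \ref{thm2}(a), $F_t\cong E_{u(t)}$ for all $t\ge s_0+2$. This proves Theorem \ref{thm3}. \qed

\end{document}
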